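\documentclass[12pt]{article}
\usepackage{amsfonts}
\usepackage{amsmath}

\title{The Lie Groups with Empty Cut Locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\startproof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{$\spadesuit$ \newline}
\def\R{\mbox{\boldmath{$R$}}}
\def\ad{{\rm ad}\,}
\def\Ad{{\rm Ad}}
\def\fg{\mathfrak g}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fh{\mathfrak h}
\def\fj{\mathfrak j}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\fq{\mathfrak q}
\def\fr{\mathfrak r}
\def\ft{\mathfrak t}
\def\fw{\mathfrak w}
\def\la{\langle}
\def\ra{\rangle}
\def\ot{\otimes}
\newcommand{\stage}[1]{\medskip\noindent{\bf #1\/}}

\begin{document}
\maketitle

\begin{abstract}
We determine which simply connected Lie groups have a left invariant
Riemannian metric with empty cut locus, or equivalently without
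conjugate points. The answer is an explicit condition on the Lie algebra.
Every simply connected homogeneous manifold without conjugate points
is isometric to one of these groups. The class is strictly larger than
the Azencott--Wilson class of groups which admit nonpositive curvature,
and the first new example has dimension $6$. We also prove that a
simply connected homogeneous manifold without conjugate points
is a symmetric space if it has a quotient of finite volume.
\end{abstract}

\section{Introduction}

\subsection{Background}

M. Coiculescu and R. Schwartz [{\bf CoS\/}] computed the cut locus
of Sol and used it to describe the metric spheres.
Coiculescu [{\bf C\/}] then studied a path of solvable groups which runs
from Sol to hyperbolic space, and along which the cut locus disappears.
Behind these papers lies a general question: which homogeneous spaces
have a cut locus at all? For a simply connected homogeneous manifold,
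the cut locus is empty exactly when there are no conjugate points.
In this case every geodesic minimizes distance forever,
the exponential map is a diffeomorphism, and all the spheres are smooth.

The classical examples have nonpositive curvature.
E. Heintze [{\bf H\/}] classified the Lie groups which admit left invariant
metrics of negative curvature, and R. Azencott and E. Wilson [{\bf AW\/}]
did the same for nonpositive curvature. Their arguments rest on
curvature inequalities and convexity. Neither tool is available when one
only knows that there are no conjugate points.
R. Gulliver [{\bf Gul\/}] showed that a metric without conjugate points
can have curvature of both signs. A recent preprint [{\bf OA\/}] constructs
a closed $3$-manifold which has such a metric but has no metric of
nonpositive curvature.

Some obstructions are known. J. O'Sullivan [{\bf OS\/}] showed that
nonabelian nilpotent groups always have conjugate points.
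C. Croke and V. Schroeder [{\bf CrS\/}], and later S. Ivanov and
V. Kapovitch [{\bf IK\/}], restricted the fundamental groups of closed
manifolds without conjugate points. A. Le Brigant, L. Lichtenfelz and
S. Preston [{\bf LLP\/}] give criteria for conjugate points along individual
geodesics of a Lie group. We know of no earlier classification of the
groups themselves.

\subsection{Main Results}

Consider a real Lie algebra of the form
$$\fg=\fa \oplus \fw \oplus \fn.$$
Here $\fa$ is an abelian subalgebra, $\fn$ is a nilpotent ideal, and
$\fw$ is an abelian ideal on which $\fa$ acts skew-symmetrically with
respect to some inner product. Any of the summands may be zero.
For $\alpha \in \fa^*$, let $\fn_\alpha \subset \fn$ be the largest
$\fa$-invariant subspace on which all the eigenvalues of $\ad H$ have
real part $\alpha(H)$, for every $H \in \fa$. We call $\alpha$ a
{\it root\/} if $\fn_\alpha \not =0$. We have $\fn=\bigoplus \fn_\alpha$ and
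$[\fn_\alpha,\fn_\beta] \subset \fn_{\alpha+\beta}$.

We call a Lie algebra {\it admissible\/} if it has such a decomposition
with the following two properties.
\begin{itemize}
\item {\bf Expansion:\/} There is $H_0 \in \fa$ with $\alpha(H_0)>0$ for
every root $\alpha$.
\item {\bf No Shear:\/} If $H \in \fa$ and $\alpha(H)=0$, then $\ad H$ is
semisimple (diagonalizable over the complex numbers) on $\fn_\alpha$.
\end{itemize}

\begin{theorem}[Main]
A simply connected Lie group has a left invariant Riemannian metric
without conjugate points if and only if its Lie algebra is admissible.
Every simply connected homogeneous Riemannian manifold without conjugate
points is isometric to such a group with a left invariant metric.
\end{theorem}

One might expect this to be the Azencott--Wilson list again. It is not.
Let $G_6$ be the simply connected group whose Lie algebra has the basis
$H_1,H_2,X_0,X_1,Y,W$ and the nonzero brackets
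\begin{equation}
\label{six}
\begin{gathered}
{}[H_1,X_1]=X_1+X_0, \qquad [H_1,X_0]=X_0, \qquad [H_2,Y]=Y,\\
[H_1,W]=[H_2,W]=[X_1,Y]=W.
\end{gathered}
\end{equation}

\begin{theorem}[Gap]
The group $G_6$ has a left invariant metric without conjugate points, but
every left invariant metric on $G_6$ has a plane of positive curvature.
No simply connected Lie group of smaller dimension has both properties.
\end{theorem}

Nothing like this happens in the presence of a lattice.

\begin{theorem}[Rigidity]
Let $M$ be a simply connected homogeneous manifold without conjugate
points. If $M$ covers a manifold of finite volume, or more generally if
its isometry group is unimodular, then $M$ is a symmetric space of
nonpositive curvature.
\end{theorem}

\noindent
{\bf Remark:\/} The Main Theorem classifies the groups. It does not list
all the metrics without conjugate points on a given admissible group.

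\subsection{Some Examples}

Let $\R$ act on $\R^2$ by ${\rm diag}(e^t,e^{-ct})$. The semidirect product
is admissible exactly when $c \leq 0$. This is the family in [{\bf C\/}],
and Sol is the case $c=1$.

Now let $\R^2$ act on $\R^2$ by the matrices
$e^s\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$.
The semidirect product has Expansion, but the $t$-direction is a shear.
So every left invariant metric on it has conjugate points, even though
some of these metrics are, on bounded sets, arbitrarily close to the
product of hyperbolic $3$-space and a line.

The group $G_6$ also involves a Jordan block, but the block acts only when
the corresponding root is nonzero. Thus $G_6$ is admissible.

\subsection{Proof Outline}

\stage{Step 1:}
In \S 2 we reduce to solvable groups and prove everything in the
definition of admissibility except for No Shear and $[\fw,\fn]=0$.
The tool is stable translation length. We borrow this idea from
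[{\bf CrS\/}] and [{\bf IK\/}].

\stage{Step 2:}
In \S 3 we rule out shear. To travel far in the direction of $\fn_\alpha$,
a path must climb until $\alpha$ is large. A shear makes the required
height a non-convex function of position. As we slide the endpoints, the
shortest path is then forced to jump.

\stage{Step 3:}
In \S 4 we put a metric on each admissible group. As in [{\bf H\/}] and
[{\bf AW\/}], we make the bracket on $\fn$ small. The curvature is then
nonpositive apart from one cubic term, which in general cannot be removed.
We defer this calculation to \S 6.

\stage{Step 4:}
In the rest of \S 4 we show that the cubic term is harmless once it is
integrated along a geodesic. Part of it is a total derivative, and the
remainder obeys an inequality of Hardy type. This is the heart of the paper.

\stage{Step 5:}
In \S 5 we assemble the three theorems.

\section{Basic Structure}

\subsection{Reduction to Solvable Groups}

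Let $M$ be a simply connected homogeneous manifold without conjugate
points, and let $\widehat G$ be a closed connected transitive group of
isometries. The absence of conjugate points means that the index form
$$I(J)=\int |\nabla_u J|^2-\la R(u,J)J,u \ra\ dt$$
is nonnegative for all compactly supported fields $J$ along all geodesics.
Here $u$ is the velocity of the geodesic.

\begin{lemma}
\label{center}
If $g \not =1$ is central in $\widehat G$, then there is a continuous
homomorphism $\phi: \widehat G \to \R$ with $\phi(g) \not =0$.
\end{lemma}

\startproof
The distance $\ell=d(x,gx)$ is a positive constant. Let $\xi(x)$ be the
unit vector pointing from $x$ to $gx$. This field is smooth and
$\widehat G$-invariant. The midpoint of the segment from $x$ to $gx$ is
also displaced by $\ell$, so the translates of this segment by powers of
$g$ form a geodesic. This geodesic is an integral curve of $\xi$.

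Let $Y_1,Y_2$ be Killing fields coming from $\widehat G$. Along the geodesic
they are Jacobi fields, and they are bounded because they are $g$-invariant.
Since $[Y_i,\xi]=0$, their constant Wronskian is $d\xi^\flat(Y_1,Y_2)$. Hence
$$I(f_1Y_1+f_2Y_2)=\int |f_1'Y_1+f_2'Y_2|^2 \pm
d\xi^\flat(Y_1,Y_2)\int (f_1f_2'-f_2f_1').$$
Replace $f_i(t)$ by $f_i(t/L)$ and let $L \to \infty$. The first integral
tends to $0$. The second is unchanged and can have either sign.
Therefore $d\xi^\flat=0$, and $\xi$ is the gradient of a function $f$.
The quantity $\phi(h)=f(hx)-f(x)$ does not depend on $x$, and $\phi(g)=\ell$.
\endproof

\begin{lemma}
\label{solvable}
The group $\widehat G$ has a solvable Lie subgroup which acts simply
transitively on $M$.
\end{lemma}

\startproof
Let $\fr$ be the radical of the Lie algebra of $\widehat G$, and let $L$
be a Levi subgroup. A connected linear semisimple group has finite center,
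so a finite index subgroup of the center of $L$ is central in $\widehat G$.
This subgroup is trivial by Lemma \ref{center}. Hence $K_L$ is compact
in the Iwasawa decomposition $L=N_LA_LK_L$. Since $M$ is contractible, the
point stabilizers are the maximal compact subgroups of $\widehat G$.
So $K_L$ fixes a point $o$, and the solvable algebra
$\fq=\fr+\fa_L+\fn_L$ generates a transitive group.

Let $\ft \subset \fq$ be the isotropy algebra of $o$. Its elements act
semisimply on $\fq$. An element of $\ft$ in the nilradical of $\fq$ is
therefore central in $\fq$. Being a Killing field which vanishes at $o$
and is invariant under a transitive group, it is zero.
So $\ft$ has a complement $\fg \subset \fq$ containing the nilradical.
This complement contains $[\fq,\fq]$, so it is an ideal. The corresponding
group $G$ has an open orbit through $o$, and an open orbit of a group of
isometries is also closed. Thus $G \to M$ is a covering map, hence a
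diffeomorphism.
\endproof

For the rest of \S 2 and all of \S 3, $G$ is a simply connected solvable
group with a left invariant metric without conjugate points. We write $\exp$
for the Lie exponential and $\fm \supset [\fg,\fg]$ for the nilradical.

\subsection{The Stable Norm}

For $X \in \fg$ define
$$\|X\|=\lim_{t \to \infty} \frac{d(1,\exp tX)}{t}.$$
This function is homogeneous and $\Ad$-invariant, and
$\|X\| \leq d(1,\exp X) \leq |X|$.
If $X$ is a critical point of $|\cdot|^2$ on its adjoint orbit, then
$\la X,[\fg,X]\ra=0$, and so $\exp tX$ is a geodesic. All geodesics of $G$
minimize, so in this case $\|X\|=|X|$.

\begin{lemma}
\label{seminorm}
On any nilpotent subalgebra $\fh$, the function $\|\cdot\|$ is a seminorm
which vanishes on $[\fh,\fh]$.
\end{lemma}

\startproof
Let $X \in \fh$ and $Z \in [\fh,\fh]$. The Campbell--Hausdorff formula gives
$\exp(-tX)\exp t(X+Z)=\exp \sum_{k \geq 1} t^kZ_k$, with $Z_k$ in the
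$(k+1)$st term of the lower central series. In a nilpotent group, a
coordinate of size $s \geq 1$ in the $j$th term contributes $O(s^{1/j})$
to the distance [{\bf Gui\/}]. So this element has distance $o(t)$ from the
identity, and $\|X+Z\|=\|X\|$. For $X,Y \in \fh$ we have
$\exp tX \exp tY \in \exp(t(X+Y)+[\fh,\fh])$. Hence
$t\|X+Y\| \leq d(1,\exp tX)+d(1,\exp tY)$. Divide by $t$ and let $t \to \infty$.
\endproof

Let $\fn$ be the kernel of the seminorm on $\fm$. It is an ideal, and
$\Ad(G)$ preserves a norm on $\fm/\fn$.

\begin{lemma}
\label{expand}
There is $H_0 \in \fg$ such that all the eigenvalues of $\ad H_0$ on $\fn$
have positive real part.
\end{lemma}

\startproof
Given $X \in \fn$, let $Y \in \fn$ be a shortest vector in the closure of
its adjoint orbit. Then $|Y|=\|Y\|=0$. So every orbit in $\fn$ has $0$ in
its closure.

The group $G$ acts on $\fn/[\fm,\fn]$ through the abelian group
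$G/\exp \fm$. Choose a complex eigenfunctional for each weight of this
action, and choose $X$ on which none of them vanishes. Some element of $G$
shrinks all these functionals on $X$ at once. This gives $H_0$ on which
every weight of $\fn/[\fm,\fn]$ has positive real part.
The weights of $\fm/\fn$ are imaginary. Hence the weights of
$\fm/[\fm,\fm]$, and therefore those of $\fm$, have nonnegative real part
at $H_0$. Each weight of $\fn$ is a weight of $\fn/[\fm,\fn]$ plus a sum of
weights of $\fm$.
\endproof

Let $\fa$ be a Cartan subalgebra. Since $\fg=\fa+\fm$, we can take
$H_0 \in \fa$. As $\ad H_0$ is nilpotent on $\fa$, we have $\fa \cap \fn=0$.
Lemma \ref{seminorm} gives $[\fa,\fa] \subset \fn$, so $\fa$ is abelian.
The generalized weight spaces of $\fa$ with nonzero weight lie in $\fm$,
and those whose weight has nonzero real part make up $\fn$. Let $\fw$ be
the sum of the others. Then $\fg=\fa \oplus \fw \oplus \fn$, and
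$\fb=\fa \oplus \fw$ is a subalgebra. Lemma \ref{seminorm} gives
$[\fw,\fw] \subset \fn \cap \fb=0$. Finally, $\exp \fa$ preserves a norm on
$\fw$, hence an inner product.

\subsection{The Euclidean Quotient}
\label{model}

Let $N=\exp \fn$. Give $G/N$ the left invariant metric which makes
$G \to G/N$ a Riemannian submersion. We identify its Lie algebra with $\fb$
and write $|\cdot|_0$ for the resulting norm.

\begin{lemma}
\label{parallel}
The elements of $\fw$ generate parallel vector fields on $G/N$.
\end{lemma}

\startproof
Let $X \in \fw$ and $t>0$. A path in $G/N$ from $1$ to $\exp tX$ lifts to a
path of the same length from $1$ to a point of $\exp(tX+\fn)$. So its length
is at least $t\|X\|$. In particular $\|X\| \leq |X|_0$.

The adjoint orbit of $X$ under $G/N$ has compact closure. Let $Y$ maximize
$|\cdot|_0$ on this closure. Then $\exp tY$ is a geodesic of $G/N$.
Its horizontal lift is a geodesic $\exp t\widetilde Y$ with
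$\widetilde Y \in Y+\fn$. Hence
$|X|_0 \leq |Y|_0=|\widetilde Y|=\|\widetilde Y\|=\|X\|$.

Thus $|\cdot|_0=\|\cdot\|$ on $\fw$. The Killing field generated by $X$
therefore has constant length, and its orbits are minimizing geodesics.
Bochner's formula gives $|\nabla X|^2={\rm Ric}(X,X)$. This quantity is
constant along each orbit, so it vanishes by Myers' theorem.
\endproof

So $G/N$ is a Riemannian product $\fw \times F$. The stabilizer of the leaf
$F$ through the identity has Lie algebra $\fw^\perp \subset \fb$, which is
therefore an abelian complement to $\fw$. We rename this complement $\fa$.
This changes none of the properties above. Now the map
$$z=W+H \ \longmapsto\ g(z)=\exp W \exp H, \hskip 20 pt W \in \fw,\ H \in \fa,$$
is an isometry from the Euclidean space $(\fb,|\cdot|_0)$ to $G/N$.
From now on we drop the subscript $0$.

Next we discard the rotations, a standard device for solvable groups
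(compare [{\bf GW\/}]). For $H \in \fa$, let $\Theta(H)$ be the part of the
Jordan decomposition of $\ad H$ which is semisimple with imaginary
eigenvalues. The derivation $\ad H-\Theta(H)$ kills $\fb$. Hence the maps
$$D_z=\ad W+\ad H-\Theta(H)$$
are commuting derivations of $\fn$ which depend linearly on $z$.
On $\fn_\alpha$ we have $D_z=\alpha(z)+\nu(z)$ with $\nu(z)$ nilpotent.
Here we set $\alpha=0$ on $\fw$.

Let $\rho(z)=e^{D_z}$. On $\fn$ we have $\Ad(g(z))=\rho(z)e^{\Theta(H)}$,
and the second factor lies in a compact group. We write $(n,z)$ for the
point $n\,g(z) \in G$. The speed of a curve $(n(t),z(t))$ is at least $|z'|$,
and it is uniformly comparable to
\begin{equation}
\label{speed}
|z'|+|\rho(-z)\,n^{-1}n'|.
\end{equation}

\section{Ruling Out Shear}

\subsection{The Main Argument}

\begin{theorem}[Shear]
If $z \in \fb$ and $\alpha(z)=0$, then $\nu(z)$ vanishes on $\fn_\alpha$.
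\end{theorem}

Taking $z \in \fw$ gives $[\fw,\fn]=0$, so that $\fw$ is an ideal. Taking
$z \in \fa$ gives No Shear. So this theorem implies that $\fg$ is admissible.

Suppose it fails for $\alpha$. Scale the metric so that $|\alpha|=1$, and
let $\eta \in \fb$ be the unit vector with $\alpha(\eta)=1$. We call
$\alpha(z)$ the {\it height\/} of $z$. The maps $\nu(y)$ with
$y \in \ker \alpha$ are nilpotent and commute. Their common kernel
$Z \subset \fn_\alpha$ is a proper subspace, so there is
$X \in \fn_\alpha \setminus Z$ which they all map into $Z$. Use a Euclidean
norm on $\fn_\alpha$ for which $|\nu(\eta)| \leq 1/2$ and $|X|=1$, and define
$$\psi(z)=\log |\rho(-z)X|.$$
For $h \geq 0$ and $y \in \ker \alpha$ we have
\begin{equation}
\label{psi}
\frac h2 \leq \psi(z)-\psi(z+h\eta) \leq \frac{3h}2, \hskip 30 pt
\psi(y)=\log|X-\nu(y)X|.
\end{equation}
Since $X \not \in Z$, the function $\psi$ is bounded below on $\ker \alpha$.

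Let $\Sigma$ be the finite set consisting of the roots and of those sums
of roots $\sigma$ with $\sigma(H_0) \leq \alpha(H_0)$. Fix a unit vector
$v \in \ker \alpha$ such that $\nu(v)X \not =0$, and such that
$\sigma(v) \not =0$ for each $\sigma \in \Sigma$ not proportional to $\alpha$.

We need an upper bound and a lower bound on distances.
We prove them in \S \ref{shadowproof} and \S \ref{summitproof}.

\begin{lemma}[Shadowing]
Given $c>0$ there is $C$ with the following property. If $u \in \fb$ is a
unit vector and $|\beta(u)| \geq c$ for all roots $\beta$, then the distance
from $(n,z)$ to $(n,z+\ell u)$ is at most $|\ell|+C$.
\end{lemma}

\begin{lemma}[Summit]
There are $\theta_0,C_0>0$, and for each $\theta>0$ a constant $C$, with the
following property. Take a path of length $\ell$ from $(1,z_0)$ to
$(\exp X,z_1)$, and let $z_*$ be a highest point of its projection to $\fb$.
Let $u_0,u_1$ be unit vectors within $\theta_0$ of $v$, with
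$\alpha(u_0) \geq \theta/2$ and $\alpha(u_1) \leq -\theta/2$. Then
$$\psi(z_*) \leq C_0\Delta+C, \hskip 30 pt
\Delta=\ell-\la u_0,z_*-z_0 \ra-\la u_1,z_1-z_* \ra \geq 0.$$
\end{lemma}

It is essential that $C_0$ does not depend on $\theta$.

\stage{1. The Endpoints:}
Put $u_0=v\cos \theta+\eta \sin \theta$ and $u_1=v\cos\theta-\eta \sin\theta$.
Fix $\theta \in (0,1)$ so small that $2\theta<\theta_0$, that
$16C_0\theta \leq 1$, and that no root vanishes on $u_0$ or $u_1$.
For large $L$ and $\tau \in [0,L^{2/3}]$ let
$$z_0=\tau v-Lu_0, \hskip 20 pt z_1=\tau v+Lu_1, \hskip 20 pt
B(z)=|z-z_0|+|z_1-z|.$$
Consider the unique geodesic from $(1,z_0)$ to $(\exp X,z_1)$. Let $\ell$ be
its length. Write its summit as $z_*=y_*+h_*\eta$ with $y_* \in \ker \alpha$.
Because there are no conjugate points, the geodesic varies continuously, so
{\it the maximum height $h_*$ is a continuous function of $\tau$.\/}
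Below, constants do not depend on $L$ or $\tau$.

Suppose $z=O(L^{2/3})$. As $L \to \infty$, the directions of $z-z_0$ and
$z_1-z$ tend to $u_0$ and $u_1$, and $\nabla B(z) \to 2\eta \sin \theta$.
Let $\psi_+=\max(\psi,0)$ and $z^+=z+2\psi_+(z)\eta$. Then $\psi(z^+) \leq 0$,
so $(1,z^+)$ and $(\exp X,z^+)$ are a bounded distance apart, by Equation
\ref{speed}. Two applications of the Shadowing Lemma give, for large $L$,
\begin{equation}
\label{upper}
\ell \leq B(z^+)+C \leq B(z)+8\theta\psi_+(z)+C.
\end{equation}

\stage{2. Locating the Summit:}
Taking $z=\tau v$ gives $\ell \leq 2L+C\log(2+\tau)$. On the other hand,
the definition of $\Delta$ reads
\begin{equation}
\label{excess}
\ell=2L+2h_*\sin \theta+\Delta.
\end{equation}
If $h_*<0$ then $\psi(z_*) \geq |h_*|/2-C$, and the Summit Lemma gives
$|h_*| \leq 2C_0\Delta+C$. So in all cases $\ell-2L \geq \Delta/2-C$.
Therefore $\Delta$ and $h_*$ are $O(\log L)$.

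Since $B(z_*) \leq \ell$, the nonnegative numbers
$|z_*-z_0|-\la u_0,z_*-z_0\ra$ and $|z_1-z_*|-\la u_1,z_1-z_*\ra$ are at most
$\Delta$. So $z_*$ is within $O(\sqrt{L\log L})$ of each of the two lines
through $\tau v$ with directions $u_0$ and $u_1$. Hence
\begin{equation}
\label{locate}
|z_*-\tau v|=O(\sqrt{L \log L}).
\end{equation}

\stage{3. The Summit is High Enough:}
We may now apply the Summit Lemma using the actual directions of $z_*-z_0$
and $z_1-z_*$. For these, $\Delta=\ell-B(z_*)$. By Equation \ref{upper},
$\psi(z_*) \leq 8C_0\theta\psi_+(z_*)+C$. Therefore
\begin{equation}
\label{high}
\psi(z_*) \leq C.
\end{equation}

\stage{4. The Jump:}
When $\tau=0$, Equation \ref{excess} gives $h_* \leq C$. When $\tau=L^{2/3}$,
Equation \ref{locate} and $\nu(v)X \not =0$ give $\psi(y_*) \to \infty$
as $L \to \infty$. By Equations \ref{psi} and \ref{high}, in this case
$h_* \to \infty$.

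Fix a large number $h$. By continuity, for each large $L$ there is $\tau$ with
$h_*=h$. For this $\tau$ we have $\psi(y_*) \leq C+3h/2$, so $\nu(y_*)X$ is
bounded in terms of $h$. Since $y \mapsto \nu(y)X$ is linear, there is
$y \in \ker \alpha$ with $\nu(y)X=0$ and with $|y-y_*|$ bounded in terms of $h$.
We have $\psi(y)=0$. Equation \ref{upper} and our formula for $\nabla B$ give
$$B(z_*) \leq \ell \leq B(y)+C=B(z_*)-2h\sin\theta+C+o(1).$$
Here $C$ does not depend on $h$. Taking first $h$ and then $L$ large, we get a
contradiction. This proves the Shear Theorem.

\subsection{Proof of the Shadowing Lemma}
\label{shadowproof}

By left invariance we can take $n=1$. The horizontal lifts of the line
$z(t)=z+tu$ are the solutions of an equation $n^{-1}n'=\rho(z(t))f(t)$, where
$f$ is uniformly bounded by Equation \ref{speed}. Put
$x(t)=\rho(-z(t))\log n(t)$. The equation becomes
$$x'=-D_ux+f+(\hbox{brackets of $f$ with one or more copies of $x$}).$$
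This system is triangular with respect to the lower central series of $\fn$.
Each component satisfies a linear equation with constant coefficients, whose
eigenvalues are real and at least $c$ in absolute value, and whose forcing
term depends only on $f$ and the earlier components. Such an equation has a
bounded solution on $\R$ whenever the forcing term is bounded. Solving in
order, we get a horizontal lift on which $x$ is uniformly bounded. It has unit
speed and stays a bounded distance from $(1,z(t))$.

\subsection{Proof of the Summit Lemma}
\label{summitproof}

Parametrize the path by arc length, with $z(t_*)=z_*$, and write
$n^{-1}n'=\rho(z(t))f(t)$ with $f$ bounded. Let $u(t)=u_0$ for $t<t_*$ and
$u(t)=u_1$ for $t>t_*$. Since $|z'| \leq 1$,
\begin{equation}
\label{defect}
\int_0^\ell |z'-u|^2\,dt \leq 2\int_0^\ell \big(1-\la u,z'\ra\big)\,dt=2\Delta.
\end{equation}

Let $U$ be the enveloping algebra of $\fn$, graded by sums of roots. Expand
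$n(\ell)=\exp X$ in iterated integrals, as in [{\bf Ch\/}], take the component
of weight $\alpha$, and apply $\rho(-z_*)$. We get
$$\rho(-z_*)X=\sum_{\beta_1+\dots+\beta_k=\alpha}\
\int_{t_1<\dots<t_k}\ \prod_{j=1}^k \rho(z(t_j)-z_*)f_{\beta_j}(t_j)\ dt.$$
The sum is finite, by Expansion. Let $\fn^-$ be the sum of the $\fn_\beta$ with
$\beta(v)<0$. By the Poincar\'e--Birkhoff--Witt theorem, the right ideal
$\fn^-U$ meets $\fn_\alpha$ trivially and contains every element whose weight
is negative on $v$. So, to bound $|\rho(-z_*)X|$, we need only bound the terms
whose partial sums $\sigma_j=\beta_1+\dots+\beta_j$ all satisfy
$\sigma_j(v) \geq 0$. For a suitable exponent $m$, the integrand of such a term
has norm at most
$$C\prod_j (1+|t_j-t_*|)^m\ \exp \sum_j \beta_j(z(t_j)-z_*).$$

Write $\beta_j=b_j\alpha+\beta_j'$, where $b_j=\beta_j(H_0)/\alpha(H_0)>0$, and
let $\sigma_j'=\beta_1'+\dots+\beta_j'$. If $\sigma_j$ is proportional to
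$\alpha$ then $\sigma_j'=0$. In particular $\sigma_k'=0$. Otherwise
$\sigma_j'(v)>0$, and for small $\theta_0$ we have $\sigma_j'(u) \geq c>0$.
In both cases $-\sigma_j'(z') \leq C_1|z'-u|^2$, with $C_1$ independent of
$\theta$. Summation by parts and Equation \ref{defect} give
$$\sum_j \beta_j'(z(t_j)-z_*)=-\sum_{j<k}\sigma_j'\big(z(t_{j+1})-z(t_j)\big)
\leq 2C_1\Delta.$$

It remains to consider $\alpha(z(t)-z_*)$. This is never positive, because
$z_*$ is a highest point. By Equation \ref{defect} it is also at most
$-\theta|t-t_*|/2+\sqrt{2\Delta|t-t_*|}$, and hence at most $-\theta|t-t_*|/4$
when $|t-t_*| \geq 32\Delta/\theta^2$. Therefore
$$\int_0^\ell (1+|t-t_*|)^m e^{b_j\alpha(z(t)-z_*)}dt \leq C(1+\Delta)^{m+1}.$$
So $|\rho(-z_*)X|$ is at most $e^{2C_1\Delta}$ times a polynomial in $\Delta$,
and we can take $C_0=2C_1+1$.

\section{Controlling the Index Form}

\subsection{The Metric}
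\label{metric}

Now let $\fg$ be any admissible algebra. On $\fn$ write $\ad H=\Theta(H)+D_H$,
as in \S \ref{model}. By No Shear, there is a single unipotent map $D$ which
preserves each $\fn_\alpha$ and satisfies
$$D_H=\alpha(H)D \hskip 20 pt \hbox{on } \fn_\alpha.$$
Given $\delta \in (0,1/2]$, choose an inner product on $\fg$ such that
\begin{enumerate}
\item the spaces $\fa$, $\fw$ and $\fn_\alpha$ are mutually orthogonal;
\item $\fa$ acts skew-symmetrically on $\fw$, and each $\Theta(H)$ is
skew-symmetric;
\item $|D-1| \leq \delta$;
\item $\la \alpha,\beta \ra>0$ for all roots $\alpha,\beta$.
\end{enumerate}
To get (3), split the filtration by the kernels of $(D-1)^k$ orthogonally and
rescale the layers. This preserves (2). To get (4), add a large multiple of
$\alpha(H_0)\beta(H_0)$ to any inner product on $\fa^*$. We fix the inner
product on $\fa$ before choosing $\delta$.

By (1) and (2), the group is isometric to the product of $\fw$ with the group
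whose Lie algebra is $\fa \oplus \fn$ with $\ad H=D_H$. So we assume that
$\fw=0$ and $\Theta=0$.

Finally we multiply the inner product on $\fn$ by $\epsilon^{-2}$, where
$0<\epsilon \leq 1$. Equivalently, we keep the inner product and replace the
bracket on $\fn$ by $\epsilon[\ ,\ ]$. We take the second point of view. No
constant below depends on $\epsilon$.

Write two vectors of $\fg$ as $u=v+p$ and $J=\zeta+\omega$, with
$v,\zeta \in \fa$ and $p,\omega \in \fn$. Define $e \in \fn$ by its components
$$e_\beta=r_\beta\omega_\beta-\beta(\zeta)p_\beta, \hskip 30 pt r_\beta=\beta(v).$$
A {\it triple\/} consists of two linearly independent roots $\alpha_1,\alpha_2$
whose sum $\alpha_3$ is a root. We count each unordered pair once. For a given
triple we abbreviate the subscript $\alpha_i$ to $i$, and we put
$z_i=\alpha_i(\zeta)$. Thus $r_3=r_1+r_2$ and $z_3=z_1+z_2$. Define
$$T=(p_1 \ot \omega_2-\omega_1 \ot p_2) \ot (r_1\omega_3-z_1p_3),$$
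$$b(x_1 \ot x_2 \ot x_3)=\la [x_1,x_2],x_3 \ra, \hskip 30 pt
b^\sharp=b \circ (D_1^t-D_2^t).$$
Here $D_i^t$ is the transpose of $D$ acting on the $i$th factor.

\begin{lemma}[Curvature]
Assuming only condition (1), we have
$$\la R(u,J)J,u \ra=-Q(e,p \wedge \omega)+\epsilon \sum_{\rm triples} b^\sharp(T)
+\epsilon\, O(|e|^2+|p \wedge \omega|^2).$$
Here $Q$ is a quadratic form which does not depend on $\epsilon$. It is positive
definite if (4) holds and $\delta$ is small.
\end{lemma}

We prove this in \S 6. Fix $\delta$ so that $Q$ is positive definite.

\subsection{The Main Argument}

Let $u(t)$ be the velocity of a geodesic and let $J(t)$ be a smooth compactly
supported field along it, both left translated to $\fg$. Define $E \geq 0$ by
$$E^2=|\nabla_uJ|^2+|e|^2+|p \wedge \omega|^2.$$
The formulas for the connection in \S 6 give
\begin{equation}
\label{flow}
\begin{aligned}
v'&=O(|p|^2), & p'&=D_v^tp-\epsilon\nabla^N_pp,\\
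\zeta'&=O(|p||\omega|+E), \hskip 20 pt &
\omega'&=D_v^t\omega-\epsilon\nabla^N_p\omega+O(E).
\end{aligned}
\end{equation}
Here $\nabla^N$ is the connection of $\fn$ with its original bracket.
We call the substitution $J \to J-cu$, with $c$ constant, a
{\it change of gauge\/}. It preserves $e$, $p \wedge \omega$, $T$, $E$ and
Equation \ref{flow}.

Fix a triple, and put
$$q^2=|p_1|^2+|p_2|^2+|p_3|^2, \hskip 20 pt m^2=r_1^2+r_3^2+q^2, \hskip 20 pt
\Omega=\frac{|r_3||T|}{m}.$$
We set $\Omega=0$ where $m=0$.

\begin{lemma}[Integration]
$\ \big|\int b^\sharp(T)\,dt\big| \leq C\int (E^2+\Omega)\,dt$.
\end{lemma}

\begin{lemma}[Window]
There are constants $c,C>0$ such that
$$\Omega(t) \leq CE(t)^2+C\int |r_3(s)|\,e^{-c|r_3(s)||s-t|}E(s)^2\,ds.$$
\end{lemma}

The constants do not depend on the geodesic or on $J$.

\begin{theorem}
\label{sufficient}
For small $\epsilon$ the metric has no conjugate points.
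\end{theorem}

\startproof
Integrating the Window Lemma over $t$ gives $\int \Omega \leq C\int E^2$.
The Curvature Lemma and the Integration Lemma then give
$I(J) \geq (c-C\epsilon)\int E^2$, with $c>0$.
\endproof

Both remaining proofs use the tensor
$$Y=r_1\,p_1 \ot \omega_2 \ot \omega_3+r_2\,\omega_1 \ot p_2 \ot \omega_3
-r_3\,\omega_1 \ot \omega_2 \ot p_3,$$
which does depend on the gauge. Expanding both sides shows that, in any gauge,
\begin{equation}
\label{TY}
T=Y+e_1 \ot \omega_2 \ot p_3+\omega_1 \ot e_2 \ot p_3-\omega_1 \ot p_2 \ot e_3.
\end{equation}

\subsection{Proof of the Integration Lemma}

Where $q=0$ we have $T=0$. So we work on a component of the set $\{q>0\}$.
Let $\bar p=p_1+p_2+p_3$ and
$\bar \omega=\omega_1+\omega_2+\omega_3-c(t)\bar p$, where $c(t)$ is chosen so
that $\bar \omega \perp \bar p$. In this section we form $Y$ using $\bar\omega$.
To compute at a given time, we change gauge so that $c=0$ at that time.
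Orthogonality then gives
\begin{equation}
\label{perp}
q|\omega| \leq E, \hskip 20 pt |p||\bar \omega| \leq E, \hskip 20 pt
Y=O(mq|\bar\omega|^2), \hskip 20 pt T=Y+O(E^2).
\end{equation}
Equation \ref{flow} becomes
$$\bar p\,'=D_v^t\bar p+O(|p|^2), \hskip 30 pt
\bar\omega'=D_v^t\bar\omega-c'\bar p+O(|p|E/q).$$
Differentiating $\la \bar p,\bar\omega \ra=0$ gives $q^2c'=O(mE+|p|E)$.
Differentiating $Y$ and using Equation \ref{perp} gives
$$Y'=(r_1D_1^t+r_2D_2^t+r_3D_3^t)Y+c'Z+O(mE^2),$$
where
\begin{align*}
Z&=r_1\,\omega_1 \ot p_2 \ot p_3+r_2\,p_1 \ot \omega_2 \ot p_3
-r_3\,p_1 \ot p_2 \ot \omega_3\\
&=e_1 \ot p_2 \ot p_3+p_1 \ot e_2 \ot p_3-p_1 \ot p_2 \ot e_3.
\end{align*}
The first line shows that $Z=O(mq^2|\bar\omega|)$ and the second shows that
$Z=O(q^2E)$. Pairing the first bound with the term $|p|E$ in $q^2c'$ and the
second with the term $mE$, we get $c'Z=O(mE^2)$.

Next, $(r_1/m^2)'=O(|p|^2/m^2)$, and
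$$r_1D_1^t+r_2D_2^t+r_3D_3^t=r_1(D_1^t-D_2^t)+r_3(D_2^t+D_3^t).$$
Therefore
$$\Big(\frac{r_1}{m^2}\,b(Y)\Big)'=\frac{r_1^2}{m^2}\,b^\sharp(Y)
+O\Big(\frac{|r_3||Y|}{m}+E^2\Big).$$
We have $1-r_1^2/m^2 \leq (|r_3|+q)/m$ and $q|Y|/m=O(E^2)$. So the right side
equals $b^\sharp(T)+O(\Omega+E^2)$. The function being differentiated is
$O(q|\bar\omega|^2)$. It vanishes outside the support of $J$ and tends to $0$ at
the zeros of $q$. Integrating over each component finishes the proof.

\subsection{Proof of the Window Lemma}

The idea is this. If $r_3>0$, then two of the three root spaces are expanding.
Unless $\omega$ is nearly proportional to $p$ on these two spaces, the
discrepancy grows until it shows up in $p \wedge \omega$. The difficulty is that
the bracket terms in Equation \ref{flow} can interfere with this growth.

\stage{1. Choosing a Scale:}
We may assume that $t=0$ and that $p$ is not identically zero, so that $p$ never
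vanishes. Reversing time if necessary, we may assume that $r_3(0)>0$.
Let $\Lambda$ be a large constant and let $k$ be the number of roots.
One of the $k+1$ intervals $(\lambda,\Lambda\lambda)$, where
$\lambda=\Lambda^{-j}r_3(0)/2$ and $1 \leq j \leq k+1$, contains none of the
numbers $r_\beta(0)$. Change the speed of the geodesic so that this $\lambda$
equals $1$. This preserves Equation \ref{flow}, and it scales $\Omega$ and $E^2$
in the same way.

Now each root is either {\it slow\/}, meaning $r_\beta(0) \leq 1$, or
{\it fast\/}, meaning $r_\beta(0) \geq \Lambda$. We write $p=p^s+p^f$ and
$\omega=\omega^s+\omega^f$ accordingly. Since
$2\Lambda \leq r_3(0) \leq 2\Lambda^{k+1}$, the root $\alpha_3$ is fast, and so is
at least one of $\alpha_1,\alpha_2$.

The {\it window\/} is the largest interval $[0,w]$, possibly infinite, with
$\int_0^w|p|^2 \leq 1$. On it each $r_\beta$ changes by at most $C$. Put
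$$a^2=E(0)^2+\int_0^w e^{-s}E(s)^2\,ds.$$
On the window $r_3$ is comparable to $\lambda$. So, undoing the scaling, we see
that it suffices to prove $\Omega(0)=O(a^2)$. The constant here may depend on
$\Lambda$. If $|p(0)| \geq 1$ this follows at once from Equation \ref{perp}.
So we assume that $|p(0)| \leq 1$.

\stage{2. Tame Functions:}
In Parts 2--5 the constants do not depend on $\Lambda$, and we take $\Lambda$
large compared with all of them. Call a function $f$ {\it tame\/} if
$|f(s)| \leq Cae^{Cs}$, and {\it weakly tame\/} if $\int_0^s|f|$ is tame.
By Cauchy--Schwarz, $E$ and $|p|E$ are weakly tame. So is the product of a tame
function with $1+|p|^2$. If $f \geq 0$ and $g$ is weakly tame, then Gronwall's
inequality gives two rules.
\begin{itemize}
\item {\it Forward:\/} If $f' \leq C(1+|p|)f+g$ and $f(0)=O(a)$, then $f$ is tame.
\item {\it Backward:\/} If $f' \geq (\Lambda/4-C|p|)f-g$ on an interval, and $f$
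satisfies a tame bound at the right endpoint, then $f$ is tame on the interval.
\end{itemize}
Since $|D-1| \leq 1/2$, the map $D_v^t$ expands fast vectors at rate at least
$\Lambda/4$, and slow vectors at rate at most $C$.

\stage{3. A Gauge for the Future:}
There is a time $s_2$ in the window at which the distance from $\omega$ to the
line spanned by $p$ is at most $ae^{s_2/2}$. If $w<\infty$, this holds because
$|p|$ times the distance is at most $E$, and $\int_0^w|p|^2=1$. If $w=\infty$,
take $s_2$ beyond the support of $J$. Change gauge so that
$|\omega(s_2)| \leq ae^{s_2/2}$.

Let $s_1$ be the first time in $[0,s_2]$ at which $|p^f| \geq |p^s|$, and let
$s_1=s_2$ if there is none. We claim that
\begin{equation}
\label{future}
|\omega^f(s_1)| \leq Cae^{Cs_1}.
\end{equation}
We may assume $s_1<s_2$. While the ratio $|p^s|/|p^f|$ lies in $[1,2]$, its
logarithmic derivative is at most $-\Lambda/8+C|p|$. Over a time $\ell$ its
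logarithm thus grows by at most $-\Lambda \ell/8+C\sqrt \ell<\log 2$. Hence
$|p^s| \leq 2|p^f|$ on $[s_1,s_2]$. Since
$|p^f||\omega^s| \leq E+|p^s||\omega^f|$, we get
$|p||\omega| \leq C(E+|p||\omega^f|)$ there. The backward rule, applied to
$|\omega^f|$, proves the claim.

Our goal in Parts 4 and 5 is the following alternative.
{\it For each fast root $\beta$, one of these statements holds at time $0$.\/}
\begin{itemize}
\item[(A)] $\omega_\beta=O(a)$.
\item[(B)] $p_\beta=O(|p|^2)$, and there is a gauge $\widetilde J$ in which
$\widetilde\omega_\beta=O(a)$ and $|p||\widetilde\omega|=O(a)$.
\end{itemize}
If $s_1=0$ then (A) is Equation \ref{future}. So suppose $s_1>0$.

\stage{4. A Gauge for the Present:}
In Parts 4 and 5 we work on $[0,s_1]$, where $|p^f| \leq |p^s|$. Here
$|p^s|' \leq C(1+|p|)|p^s|$, so that $|p(s)| \leq C|p(0)|e^{Cs}$.
Choose the constant $c$ so that $\widetilde J=J+cu$ satisfies
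$\widetilde\omega^s(0) \perp p^s(0)$. Let $y=|p^s||\widetilde\omega^s|$.
Then $y(0) \leq E(0)$. From
$|p^s||\widetilde\omega^f| \leq E+|p^f||\widetilde\omega^s|$ and
Equation \ref{flow} we get
$$|p||\widetilde\omega| \leq C(E+y), \hskip 30 pt y' \leq C(1+|p|)y+C|p|E.$$
By the forward rule $y$ is tame. Hence $|p||\widetilde\omega|$ is weakly tame,
it is $O(a)$ at time $0$, and $\widetilde\zeta(s)-\widetilde\zeta(0)$ is tame.

Fix a fast root $\beta$. Let $\Phi=-\epsilon(\nabla_p^Np)_\beta$ be the bracket
term in the equation for $p_\beta$, and define
$$P(s)=\exp\Big(-D^t\int_0^s r_\beta\Big), \hskip 30 pt
\kappa=\int_0^{s_1}P(s)\Phi(s)\,ds.$$
We have $|P(s)| \leq e^{-\Lambda s/4}$, so $\kappa=O(|p(0)|^2)$. Variation of
constants gives
$$P(s_1)p_\beta(s_1)=p_\beta(0)+\kappa, \hskip 30 pt
P(s_1)\widetilde\omega_\beta(s_1)=\widetilde\omega_\beta(0)+O(a).$$
Since $\omega=\widetilde\omega-cp$, these formulas and Equation \ref{future} give
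\begin{equation}
\label{kick}
\omega_\beta(0)=c\kappa+O(a).
\end{equation}

\stage{5. The Bracket Term:}
Let $\mu=\beta(\widetilde\zeta(0))/r_\beta(0)$. We claim that
\begin{equation}
\label{resonance}
\mu\kappa=O(a).
\end{equation}
Since $\la \nabla^N_pp,x \ra=\la [x,p],p \ra$, the term $\Phi$ is a sum of linear
functions of the tensors $p_\sigma \ot p_\tau$, where $\sigma$ and
$\tau=\sigma+\beta$ are roots. As $\widetilde\zeta(s)-\widetilde\zeta(0)$ is tame,
it suffices to show that $\beta(\widetilde\zeta)\,p_\sigma \ot p_\tau/r_\beta(0)$
is weakly tame. Let $F=p_\sigma \ot \omega_\tau-\omega_\sigma \ot p_\tau$. This is
a block of $p \wedge \omega$, so it is gauge invariant and $|F| \leq E$.
The definition of $e$ gives
$$\beta(\widetilde\zeta)\,p_\sigma \ot p_\tau
=r_\beta\,p_\sigma \ot \widetilde\omega_\tau+r_\sigma F+O(|p|E).$$
Only the middle term needs attention, and only when
$|r_\sigma(0)|>2r_\beta(0)$. In this case $r_\sigma$ and $r_\tau$ have the same
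sign throughout the window. By Equation \ref{flow},
$$F'=(r_\sigma D^t \ot 1+r_\tau\, 1 \ot D^t)F+O(|p|E).$$
If the sign is negative then $|r_\sigma||F| \leq -2|F|'+C|p|E$. Since
$|F(0)| \leq a$, the function $r_\sigma F$ is weakly tame. If the sign is positive
then $r_\sigma|F| \leq 2|F|'+C|p|E$, and both roots are fast. By Equation
\ref{future} and our bound on $|p|$, the function $F$ satisfies a tame bound at
$s_1$. So $F$ is tame by the backward rule, and again $r_\sigma F$ is weakly tame.
This proves Equation \ref{resonance}.

Now we work at time $0$. The definition of $e_\beta$ gives
$\widetilde\omega_\beta=\mu p_\beta+O(a)$. So Equation \ref{kick} implies
$$(\mu-c)p_\beta=c\kappa+O(a).$$
If $|p_\beta| \leq 4|\kappa|$, then (B) holds by Equation \ref{resonance}.
If $|\mu| \geq |c|/2$, then $c\kappa=O(a)$ by the same equation. In the remaining
case the last display gives $|c||p_\beta|/2 \leq |c||p_\beta|/4+Ca$, and again
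$c\kappa=O(a)$. In these last two cases (A) follows from Equation \ref{kick}.

\stage{6. Conclusion:}
Choose $i \in \{1,2\}$ with $\alpha_i$ fast, and let $j$ be the other index.
We find a gauge in which, at time $0$, the three products
$$|p_1||\omega_2||\omega_3|, \hskip 20 pt |\omega_1||p_2||\omega_3|, \hskip 20 pt
|\omega_1||\omega_2||p_3|$$
are $O(a^2)$, and the products $|p_l||\omega_{l'}|$ with $l \not =l'$ are $O(a)$.

If (B) holds for $\alpha_i$ or $\alpha_3$, we use the gauge in (B). One of the
three products is $O(|p|^2|\widetilde\omega|^2)$ and the other two are
$O(a|p||\widetilde\omega|)$. Otherwise (A) holds for both roots, and we use the
gauge of Part 3. Then $\omega_i$ and $\omega_3$ are $O(a)$, and for $l=i,3$ we have
$|p_l||\omega_j| \leq E+|p_j||\omega_l|=O(a)$. Since $|p| \leq 1$, all the bounds
follow.

Equation \ref{TY} now gives $|T| \leq C(m+1)a^2$. Since $r_3 \leq m$ and
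$r_3 \leq 2\Lambda^{k+1}$, we get $\Omega(0)=O(a^2)$, as required.

\section{The Main Results}

\subsection{Proof of the Main Theorem}

By Lemma \ref{solvable}, a simply connected homogeneous manifold without conjugate
points is isometric to a solvable group with a left invariant metric. If the
manifold is a Lie group to begin with, we apply the lemma to the group of left
translations, and we see that this group is itself solvable. By \S 2 and the Shear
Theorem, the Lie algebra is admissible. The converse is Theorem \ref{sufficient}.

\subsection{Proof of the Gap Theorem}

The algebra in Equation \ref{six} is admissible, with $\fa$ spanned by $H_1,H_2$.
It has a single triple, whose root spaces are spanned by $\{X_0,X_1\}$, by $Y$,
and by $W$. So $G_6$ has a metric without conjugate points.

The absence of nonpositive curvature falls within the scope of [{\bf AW\/}], but
a direct proof is short. Suppose $G_6$ has a left invariant metric of nonpositive
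curvature. If $H \perp \fn$ then $\exp tH$ is a geodesic. Killing fields have
convex length along it, so $t \mapsto |e^{-t\,\ad H}x|$ is convex for all
$x \in \fg$. Take $x=x'+x''$, where $[H,x']=0$ and $x''$ is a generalized
eigenvector with nonzero eigenvalue. The convex function tends to $|x'|$ at one
end, so $|x'+x''| \geq |x'|$. This holds for all multiples of $x''$, so
$x' \perp x''$.

Apply this to a vector $H \perp \fn$ which lies in $H_1+H_2+\fn$. Such a vector is
conjugate to $H_1+H_2$, so after an inner automorphism we have $\fa \perp \fn$.
Applying it next to $H_1$ and $H_2$, we find that the three root spaces are
orthogonal. So the Curvature Lemma applies, with $\epsilon=1$.

Take $v=H_1$ and $\zeta=H_2$, and put $p=s(X_0+W)$ and $\omega=s(Y+W)$. Then $e=0$
and $T=s^3X_0 \ot Y \ot W$. Hence
$$\la R(u,J)J,u \ra=s^3\big\la [(D^t-1)X_0,Y],W \big\ra+O(s^4).$$
The vector $(D^t-1)X_0$ is orthogonal to $X_0$, and its inner product with $X_1$
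is $|X_0|^2$. So it has a nonzero $X_1$-coefficient, and the coefficient of $s^3$
is nonzero. For small $s$ of the correct sign the curvature is positive, a
contradiction.

Finally, consider an admissible algebra of dimension at most $5$. If it has a
triple, then $\dim \fa=2$ and there are exactly three root spaces, all lines.
So $D=1$ and $b^\sharp=0$. Thus the cubic term is always absent, and by the
Curvature Lemma the metric of \S \ref{metric} has nonpositive curvature for small
$\epsilon$.

\subsection{Proof of the Rigidity Theorem}

A group containing a lattice is unimodular. So in either case the identity
component $\widehat G$ of the isometry group is unimodular. We use the notation
from the proof of Lemma \ref{solvable}, and we write $\widehat \fg$ for the Lie
algebra of $\widehat G$.

The nilpotent ideal $\fj=[\widehat \fg,\fr]$ lies in the nilradical of $\fq$, hence
in $\fg$. Since $\widehat \fg/\fj$ is reductive, $\ad H_0$ has trace zero on $\fj$.
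By Expansion, $\fj \cap \fn=0$. So the weights of $\fg$ on $\fj$ are imaginary.
The same is true for $\ft$, and hence for $\fq=\fg+\ft$. But $\fa_L$ acts
diagonalizably with real eigenvalues. So it kills $\fj$, and therefore all of $\fr$.

It follows that every noncompact simple factor of $L$ commutes with $\fr$ and
splits off from $\widehat \fg$. The maximal compact subgroup of such a factor fixes
$o$. It acts irreducibly and nontrivially on the part of $T_oM$ coming from that
factor, and trivially on the parts coming from the other summands of
$\widehat \fg$. So these parts are orthogonal, and $M$ is the Riemannian product of
a symmetric space of noncompact type with a manifold $M'$ on which $\fr$ is
transitive.

All the weights of $\fr$ on itself are imaginary. As in Lemma \ref{solvable}, an
ideal of $\fr$ acts simply transitively on $M'$. Since $M'$ has no conjugate
points, Lemma \ref{expand} gives $\fn=0$ for this ideal. By \S \ref{model}, $M'$ is
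a Euclidean space.

\section{Technical Calculations}

\subsection{The Connection}

We keep the notation of \S \ref{metric}. Write $D=S+K$, with $S$ symmetric and $K$
skew-symmetric, and likewise $D_H=S_H+K_H$. Define $h:\fn \times \fn \to \fa$ by
$\la h(x,y),H \ra=\la S_Hx,y \ra$. For $H,H' \in \fa$ and $x,y \in \fn$, Koszul's
formula gives
$$\nabla_HH'=0, \hskip 12 pt \nabla_Hx=K_Hx, \hskip 12 pt
\nabla_xH=-S_Hx, \hskip 12 pt \nabla_xy=\epsilon\nabla^N_xy+h(x,y).$$
Since $S_v\omega-S_\zeta p=Se$, the covariant derivative of $J$ along a curve with
velocity $u$ is
$$\big(\zeta'+h(p,\omega)\big)+
\big(\omega'-D_v^t\omega+\epsilon\nabla^N_p\omega+Se\big).$$
This gives the second line of Equation \ref{flow}. Taking $J=u$ gives the first.

\subsection{Proof of the Curvature Lemma}

The maps $K_H$ commute with each other, as do the maps $S_H$. So $R(H,H')=0$.
On $\fn_\beta$ we find $R(H,x)H'=\beta(H)\beta(H')(S^2+[S,K])x$. The remaining
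components come from the Gauss and Codazzi equations for $N$. Altogether,
$$\la R(u,J)J,u \ra=-Q+\epsilon^2\la R^N(p,\omega)\omega,p \ra
+\epsilon\big(A_v(p,\omega,\omega)-A_\zeta(p,\omega,p)\big),$$
where
$$Q=\la (S^2+[S,K])e,e \ra+\la h(p,p),h(\omega,\omega) \ra-|h(p,\omega)|^2,$$
$$A_H(x,y,w)=2\big\la \nabla^N_x(S_Hy)-\nabla^N_y(S_Hx)-S_H[x,y],\ w \big\ra.$$
The $R^N$ term is $O(|p \wedge \omega|^2)$. The last two terms of $Q$ make up a
quadratic form in $p \wedge \omega$ which depends continuously on $D$. When $D=1$,
in an orthonormal basis of root vectors with roots $\beta_i$, we have
$$Q=|e|^2+\sum_{i<j}\la \beta_i,\beta_j \ra\,(p \wedge \omega)_{ij}^2.$$
So $Q$ is positive definite when the roots make acute angles and $\delta$ is small.

It remains to treat the term containing $A$. Write $\{x,y;w\}=\la [x,y],w \ra$.
By Koszul's formula,
\begin{align*}
A_H(x,y,w)={}&\{S_Hx,y;w\}+\{x,S_Hy;w\}-2\{x,y;S_Hw\}\\
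&+\{w,x;S_Hy\}-\{w,S_Hx;y\}\\
&+\{y,w;S_Hx\}-\{S_Hy,w;x\}.
\end{align*}
This is antisymmetric in $x,y$. We split it according to the roots involved in the
brackets. If they are all proportional to one root $\beta$, then $H$ enters only
through the factor $\beta(H)$, and the contribution is $O(|e||p \wedge \omega|)$.

Now consider a triple. For $\beta \in \fa^*$ and a cyclic permutation $(i,j,k)$ of
$(1,2,3)$, put
$$\Pi_i(\beta)=\big(\beta(v)\omega_i-\beta(\zeta)p_i\big) \ot
(p_j \ot \omega_k-\omega_j \ot p_k),$$
with the factors rearranged into the order $1,2,3$. The three lines of the formula
for $A_H$ produce terms in $\Pi_3$, $\Pi_1$ and $\Pi_2$ respectively. The total
contribution is $b$ applied to
$$S_1(\Pi_3-\Pi_2)(\alpha_1)+S_2(\Pi_3-\Pi_1)(\alpha_2)
+S_3(\Pi_1+\Pi_2-2\Pi_3)(\alpha_3).$$
We have the Pl\"ucker relation $\Pi_1+\Pi_2+\Pi_3=0$. We also have
$\Pi_i(\alpha_i)=O(|e||p \wedge \omega|)$ and $\Pi_3(\alpha_1)=T$. So, up to
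$O(|e||p \wedge \omega|)$, the three terms above are $2S_1T$, $-2S_2T$ and $0$.

Finally, choose $H$ with $\alpha_1(H)=1$ and $\alpha_2(H)=0$. Since $D_H$ is a
derivation, $[Dx_1,x_2]=D[x_1,x_2]$. By symmetry this also equals $[x_1,Dx_2]$.
Hence $b \circ D_1=b \circ D_2$, and therefore
$$2b\big((S_1-S_2)T\big)=b\big((D_1^t-D_2^t)T\big)=b^\sharp(T).$$
This proves the Curvature Lemma.

\section{References}

\noindent
[{\bf AW\/}] R. Azencott and E. N. Wilson, {\it Homogeneous manifolds with negative
curvature I\/}, Trans. Amer. Math. Soc. {\bf 215\/} (1976)

\medskip\noindent
[{\bf C\/}] M. P. Coiculescu, {\it An Interpolation from Sol to Hyperbolic Space\/},
arXiv 2005.06430 (2020)

\medskip\noindent
[{\bf Ch\/}] K.-T. Chen, {\it Integration of paths, geometric invariants and a
generalized Baker--Hausdorff formula\/}, Annals of Math. {\bf 65\/} (1957)

\medskip\noindent
[{\bf CoS\/}] M. P. Coiculescu and R. E. Schwartz, {\it The Spheres of Sol\/},
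arXiv 1911.04003 (2019)

\medskip\noindent
[{\bf CrS\/}] C. Croke and V. Schroeder, {\it The fundamental group of compact
manifolds without conjugate points\/}, Comment. Math. Helv. {\bf 61\/} (1986)

\medskip\noindent
[{\bf GW\/}] C. S. Gordon and E. N. Wilson, {\it Isometry groups of Riemannian
solvmanifolds\/}, Trans. Amer. Math. Soc. {\bf 307\/} (1988)

\medskip\noindent
[{\bf Gui\/}] Y. Guivarc'h, {\it Croissance polynomiale et p\'eriodes des fonctions
harmoniques\/}, Bull. Soc. Math. France {\bf 101\/} (1973)

\medskip\noindent
[{\bf Gul\/}] R. Gulliver, {\it On the variety of manifolds without conjugate
points\/}, Trans. Amer. Math. Soc. {\bf 210\/} (1975)

\medskip\noindent
[{\bf H\/}] E. Heintze, {\it On homogeneous manifolds of negative curvature\/},
Math. Ann. {\bf 211\/} (1974)

\medskip\noindent
[{\bf IK\/}] S. Ivanov and V. Kapovitch, {\it Manifolds without conjugate points and
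their fundamental groups\/}, J. Differential Geom. {\bf 96\/} (2014)

\medskip\noindent
[{\bf LLP\/}] A. Le Brigant, L. Lichtenfelz and S. C. Preston, {\it Conjugate points
on Lie groups with left-invariant metrics\/}, arXiv 2408.03854 (2024)

\medskip\noindent
[{\bf OA\/}] OpenAI, {\it A Three-Manifold Without Conjugate Points and Without a
Nonpositively Curved Metric\/}, preprint, github.com/openai/math (2026)

\medskip\noindent
[{\bf OS\/}] J. J. O'Sullivan, {\it Manifolds without conjugate points\/},
Math. Ann. {\bf 210\/} (1974)

\end{document}
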